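\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathcal B}
\newcommand{\II}{\mathcal I}
\newcommand{\NN}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\title{Continuity of the density of states\\ for the two-dimensional Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Wegner's estimate, the Anderson model has a bounded density of states whenever its single-site density is bounded. Beyond one dimension, further regularity has required strong disorder, localization or a special distribution. We prove that on $\Z^2$ and on slabs the density of states is continuous at every energy and for every bounded single-site density, with or without a constant magnetic field. For an arbitrary single-site distribution, we also show that the eigenvalue counting function is asymptotically normal at every energy. Both results rest on a mean-square form of stabilization, which holds in windows that grow in two directions and needs no information on the eigenfunctions.
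\end{abstract}

\section{Introduction}
\label{int_sec}

The Anderson model describes an electron in a disordered crystal by adding independent random potentials to a hopping operator on a lattice. Its most basic spectral characteristic is the \emph{integrated density of states} $\NN(E)$, the number of eigenvalues per site below the energy $E$. We refer to \cite{aw,km} for background.

Wegner \cite{wegner} showed that $\NN$ is Lipschitz if the potentials have a bounded density. Hence, the \emph{density of states} $\nu=\NN'$ exists almost everywhere and is bounded. It is expected that $\nu$ stays regular even at energies where the eigenfunctions change their character. However, Wegner's estimate does not even say that the derivative exists at a prescribed energy.

More is known in several special regimes. On the line and on one-dimensional strips, $\nu$ is smooth under mild assumptions \cite{ck,ks,st}. In higher dimensions, sufficiently regular single-site densities lead to a smooth or analytic $\nu$ at strong disorder \cite{bckp,cfs}, and to a differentiable $\nu$ in regions of exponential localization \cite{dkm}. For Cauchy potentials, $\nu$ is explicit \cite{lloyd}. To our knowledge, the continuity of $\nu$ at all energies and all disorder strengths has remained open in every dimension $d\ge2$, even for uniform or Gaussian potentials. In the presence of a magnetic field this cannot be settled through localization alone, because localization bounds must break down where the Hall conductance changes \cite{ag,bes}.

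The picture for fluctuations is similar. In one dimension, the eigenvalue counting function is asymptotically normal \cite{rez}; see also \cite{kp}. In higher dimensions, central limit theorems are available for polynomial and continuously differentiable test functions \cite{dolai,gw}. These do not cover the counting function, whose test function jumps.

In this paper, we resolve both questions in two dimensions. Our framework resembles the approach of Cipriani, Hirsch and Vittorietti \cite{chv} to topological statistics of sliced data, which builds on \cite{py}. They work in windows that grow in two directions and have a fixed thickness. They resample the input in one cell, bound the effect on the statistic, and use \emph{stabilization} to show that this effect does not depend on distant input. Their stabilization is geometric, and is secured by counting only features of bounded size. For eigenvalue counts, the resampling bound is immediate, but geometric stabilization would amount to a form of localization.

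We show that in such windows a mean-square version of stabilization comes for free, provided that one resamples whole squares of a suitable size. We then use it in two ways. As in \cite{chv}, it yields asymptotic normality. In addition, it makes the mean effect of resampling a single site converge uniformly in the energy. This mean effect determines the density of states, and continuity follows.

Dimension two enters because the perimeter of a square has the same order as the standard deviation of a sum over its area. Playing a deterministic boundary bound against the unbounded tail of a Gaussian is the idea of Aizenman and Wehr \cite{aizwehr}. Multiscale versions with doubly logarithmic rates appear in \cite{chatterjee} and, without monotonicity, in \cite{dhp}. Recently, Su \cite{su} has put forward a boundary comparison method for Gaussian fluctuations in planar Euclidean optimization. We use no result from these papers, and we claim no priority for the general principle that perimeter bounds lead to planar central limit theorems.

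The paper has the following structure. Section \ref{mod_sec} introduces the model and the stabilization conditions and states the results. In Section \ref{ex_sec}, we check the conditions for spectral statistics and discuss specific operators. Section \ref{conc_sec} lists questions that remain open. The proofs of the theorems are given in the supplementary material.

\section{Methodology and main results}
\label{mod_sec}

Sections \ref{model_sec} and \ref{stat_sec} describe the operators and their statistics. Sections \ref{method_sec} and \ref{cond_sec} develop the stabilization principle for general functions of independent inputs. Section \ref{res_sec} contains the two spectral theorems.

\subsection{Model}
\label{model_sec}

Fix a thickness $h\ge1$. The \emph{sites} are the elements of $\Z^2\times\{1,\dots,h\}$. Translations act on the planar coordinate, and the distance between two sites is the $\ell^\infty$-distance between their planar coordinates. The \emph{hopping operator} $H_0$ is a deterministic Hermitian matrix indexed by the sites, with the following properties.
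\begin{itemize}
\item[\bf (H1)] For some integer $R\ge1$, we have $H_0(x,y)=0$ if $x$ and $y$ are at distance more than $R$.
\item[\bf (H2)] For every $z\in\Z^2$ there is a function $u_z$ of modulus one such that
$H_0(x+z,y+z)=u_z(x)H_0(x,y)\overline{u_z(y)}$ for all $x,y$.
\item[\bf (H3)] For every site $x$ there is a site $y\ne x$ with $H_0(y,x)\ne0$.
\end{itemize}
In particular, $H_0$ is bounded. We study $H:=H_0+V$, where $V$ is diagonal and its entries $V_x$ are iid with law $\mu$. The $h$ potentials above $z\in\Z^2$ are collected in a vector $\omega_z$.

Put $Q_n:=\{1,\dots,n\}^2$. A \emph{square of side $\ell$} is a translate of $Q_\ell$. For $B\subseteq\Z^2$, we write $H_B$ for the restriction of $H$ to the sites above $B$. The set $\partial B$ consists of those sites above $B$ that are within distance $R$ of a site not above $B$. Thus, $|\partial B|\le4Rh\ell$ for a square of side $\ell$. The operator in the window $Q_n$ is
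$$H_n:=H_{Q_n}+\tau_n,$$
where the \emph{boundary term} $\tau_n$ is any deterministic Hermitian matrix supported on $\partial Q_n\times\partial Q_n$. This includes the usual Dirichlet, Neumann and periodic boundary conditions.

\subsection{Spectral statistics}
\label{stat_sec}

For a function $\varphi\colon\R\to\R$ of finite total variation $\|\varphi\|_{\mathsf{TV}}$, we set $T_n(\varphi):=\Tr\varphi(H_n)$. The choice $\varphi=\one_{(-\infty,E]}$ gives the number $N_n(E)$ of eigenvalues not exceeding $E$. It is standard that
$$\NN(E):=\lim_{n\to\infty}\frac{\E[N_n(E)]}{hn^2}$$
exists and does not depend on the boundary terms \cite{aw,km}. If $\mu$ has a bounded density, then the measure with distribution function $\E[N_n(\cdot)]/(hn^2)$ has a density $\nu_n$, the \emph{finite-volume density of states}. We always use the version of $\nu_n$ given in Lemma \ref{thr_lem}.

\subsection{Method: resampling a square}
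\label{method_sec}

Here and in Section \ref{cond_sec}, $\{\omega_z\}_{z\in\Z^2}$ can be any iid family. Let $F$ be a bounded measurable function of $\omega_{Q_n}:=\{\omega_z\}_{z\in Q_n}$. We write $\E_B$ for integration over $\omega_B$ with all other variables fixed, and put
$$\Delta_BF:=F-\E_BF,\qquad g_B:=\E[F\,|\,\omega_B]-\E[F].$$
So $\Delta_BF$ is the effect of resampling $B$, averaged over the new sample, and $g_B$ is the part of this effect that is visible from within $B$. If $B$ is a square of side $\ell$, we identify $\omega_B$ with a configuration on $Q_\ell$ by translation. In particular, the functions $g_z:=g_{\{z\}}$ are all defined on the same space, and we can form the \emph{mean one-cell effect}
$$\gamma_F:=\frac1{n^2}\sum_{z\in Q_n}g_z.$$
Throughout, $\|\cdot\|_2$ is the $L^2$-norm with respect to the law of the inputs.

\subsection{Stabilization conditions}
\label{cond_sec}

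Fix a family $f=\{f_\ell\}_{\ell\ge1}$, where $f_\ell$ is a bounded measurable function of configurations on $Q_\ell$.

\begin{definition}[Regularity]
A bounded measurable function $F$ of $\omega_{Q_n}$ is \emph{$(f,K)$-regular} if the following conditions hold.
\begin{itemize}
\item[\bf (S1)] Changing one variable $\omega_z$ changes $F$ by at most $K$.
\item[\bf (S2)] For every $\ell$ and every square $B\subseteq Q_n$ of side $\ell$, there is a measurable function $F^B$ of $\omega_{Q_n\setminus B}$ such that $|F-f_\ell(\omega_B)-F^B|\le K\ell$.
\end{itemize}
\end{definition}

Condition {\bf (S2)} only says that the surroundings of a square influence $\Delta_BF$ by $O(\ell)$, which is the size of $\Delta_BF$ itself. The next theorem improves this to $o(\ell)$ in mean square, for a typical square at a suitable scale.

\begin{theorem}[Mean-square stabilization]
\label{stab_thm}
There are universal constants $C$ and $N_0$ with the following property. Let $n,n'\ge N\ge N_0$, let $F$ and $F'$ be $(f,K)$-regular on $Q_n$ and $Q_{n'}$, and put $\e:=K(\log\log N)^{-1/2}$. Then there are an integer $\ell\le N^{1/4}$ and families $\BB$, $\BB'$ of disjoint squares of side $\ell$ in $Q_n$, $Q_{n'}$, each covering all but a fraction at most $2N^{-3/4}$ of its window, such that
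\begin{equation}
\label{stab_eq}
\frac1{|\BB||\BB'|}\sum_{B\in\BB}\sum_{B'\in\BB'}\E\Big[\big(\Delta_BF(\omega)-\Delta_{B'}F'(\omega')\big)^2\Big]\le C\e^2\ell^2.
\end{equation}
In the summand indexed by $(B,B')$, we take $\omega'_{B'}=\omega_B$, and the remaining variables of $\omega'$ are independent of $\omega$.
\end{theorem}

\begin{corollary}
\label{stab_cor}
In the setting of Theorem \ref{stab_thm}, after enlarging $C$,
\begin{itemize}
\item[\rm (a)] $\big\|F-\E[F]-\sum_{B\in\BB}g_B\big\|_2\le C\e n$;
\item[\rm (b)] $\big|\sqrt{\Var(F)}/n-\sqrt{\Var(F')}/n'\big|\le C\e$;
\item[\rm (c)] $\|\gamma_F-\gamma_{F'}\|_2\le C\e$.
\end{itemize}
\end{corollary}

\subsection{Continuity and asymptotic normality}
\label{res_sec}

We can now state the main result.

\begin{theorem}[Continuity of the density of states]
\label{dos_thm}
Assume {\bf (H1)}--{\bf (H3)}, and that $\mu$ has a bounded density $\rho$. Then $\NN$ is continuously differentiable on $\R$. Moreover, $\nu_n\to\nu:=\NN'$ uniformly on compact sets of energies and uniformly over the boundary terms.
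\end{theorem}

The density $\rho$ need not be continuous, and there is no condition on the strength of the disorder. The uniform convergence also identifies the intensity of the eigenvalue process on the scale of the level spacing. Indeed, for \emph{every} $E\in\R$ and $s<s'$, the expected number of eigenvalues of $H_n$ in $E+[s,s']/(hn^2)$ tends to $(s'-s)\nu(E)$.

The second result needs no density, so that it also covers Bernoulli potentials. We write $d_{\mathsf W}$ for the $1$-Wasserstein distance and $Z$ for a standard normal random variable.

\begin{theorem}[Asymptotic normality]
\label{clt_thm}
Assume {\bf (H1)} and {\bf (H2)}. Let $\mu$ be arbitrary and let $\varphi$ have finite total variation. Then $\Var(T_n(\varphi))/n^2$ converges to a limit $\sigma^2(\varphi)$ that does not depend on the boundary terms, and for $n\ge N_0$,
$$d_{\mathsf W}\Big(\frac{T_n(\varphi)-\E[T_n(\varphi)]}n,\ \sigma(\varphi)Z\Big)\le\frac{C\|\varphi\|_{\mathsf{TV}}}{\sqrt{\log\log n}},$$
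where $C$ depends only on $R$ and $h$. Let $a:=\inf\supp\mu$ and $b:=\sup\supp\mu$, possibly infinite. If the open interval $(E-b,E-a)$ meets the spectrum of $H_0$, then the limiting variance of $N_n(E)$ is positive.
\end{theorem}

Since $T_n$ is linear in $\varphi$, the Cram\'er--Wold device gives joint asymptotic normality of the counts at finitely many energies.

\section{Examples}
\label{ex_sec}

We first verify that $F=T_n(\varphi)$ is regular. For Hermitian matrices $A$, $A'$ of the same size,
\begin{equation}
\label{rank_eq}
|\Tr\varphi(A)-\Tr\varphi(A')|\le\|\varphi\|_{\mathsf{TV}}\operatorname{rank}(A-A').
\end{equation}
Indeed, under a perturbation of rank one the eigenvalues interlace, so that they move along intervals with disjoint interiors. The general case follows by iteration.

\emph{Condition {\bf (S1)}.} Changing $\omega_z$ is a perturbation of rank at most $h$.

\emph{Condition {\bf (S2)}.} Put $f_\ell:=\Tr\varphi(H_{Q_\ell})$. By {\bf (H2)}, we have $\Tr\varphi(H_B)=f_\ell(\omega_B)$ for every square $B$ of side $\ell$. For $B\subseteq Q_n$, let $M_B$ be the restriction of $H_n$ to the sites above $Q_n\setminus B$. The sites of $\partial Q_n$ above $B$ belong to $\partial B$. Therefore, each non-zero entry of $H_n-(H_B\oplus M_B)$ has its row or its column in $\partial B$, and this matrix has rank at most $8Rh\ell$. Now apply \eqref{rank_eq} and take $F^B:=\Tr\varphi(M_B)$.

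Hence, for all $n$ and all boundary terms,
\begin{equation}
\label{reg_eq}
T_n(\varphi)\text{ is $(f,K)$-regular with }K=8Rh\|\varphi\|_{\mathsf{TV}}.
\end{equation}
For the counting function, $K=8Rh$ does not depend on the energy.

\begin{example}[Anderson model]
Let $h=1$ and let $H_0$ be the adjacency matrix of $\Z^2$. Theorem \ref{dos_thm} applies, for instance, to Gaussian potentials of any positive variance and to uniform potentials on $[-W,W]$ for any $W>0$. As $H_0$ has spectrum $[-4,4]$, Theorem \ref{clt_thm} gives a non-degenerate Gaussian limit for $N_n(E)$ whenever $a<b$ and $a-4<E<b+4$. At all other energies, the count with $\tau_n=0$ is deterministic. Slabs in $\Z^3$ and other periodic planar lattices correspond to $h>1$.
\end{example}

\begin{example}[Constant magnetic field]
For $\alpha\in\R$, let $H_0(x,x+e_1)=1$ and $H_0(x,x+e_2)=e^{2\pi\mathrm i\alpha x_1}$, with conjugate entries in the opposite directions. Then {\bf (H2)} holds with $u_z(x)=e^{-2\pi\mathrm i\alpha z_1x_2}$. Thus, the disordered Hofstadter model has a continuous density of states for every flux, including at the energies of its quantum Hall transitions.
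\end{example}

\section{Conclusion and perspective}
\label{conc_sec}

We have shown that in windows growing in two directions, a rank bound is enough to make eigenvalue counts stabilize in mean square. This gives the continuity of the density of states and a central limit theorem at every energy. Three questions remain.

First, our argument does not extend to $\Z^d$ with $d\ge3$, where the boundary bound $\ell^{d-1}$ exceeds the fluctuation scale $\ell^{d/2}$. Second, the density of states should be far more regular than continuous, but a doubly logarithmic rate cannot give even H\"older continuity. Third, we obtain asymptotic normality only at finitely many energies at a time. A functional version, in the spirit of the one for persistent Betti numbers in \cite{chv}, would require better bounds on increments in the energy.

\newpage
\section*{Supplementary material}
\appendix

\section{Proof of Theorem \ref{stab_thm} and Corollary \ref{stab_cor}}

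We use two classical tools. The first is the Berry--Esseen theorem in its Kolmogorov and Wasserstein forms \cite[Chapters 3 and 4]{cgs}. There is a universal $C_0\ge1$ such that if $W$ is a sum of independent centered random variables, each bounded in absolute value by $r$, and $s^2:=\Var(W)>0$, then
\begin{equation}
\label{be_eq}
\sup_{u\in\R}|\P(W>u)-\P(sZ>u)|\le C_0r/s,\qquad d_{\mathsf W}(W,sZ)\le C_0r.
\end{equation}

The second is the Hoeffding decomposition \cite{es}. We have $F=\sum_{S\subseteq Q_n}F_S$ with the orthogonal terms $F_S:=\prod_{z\in S}\Delta_{\{z\}}\prod_{z\in Q_n\setminus S}\E_{\{z\}}F$, and
\begin{equation}
\label{hoef_eq}
\Delta_BF=\sum_{S\cap B\ne\varnothing}F_S,\qquad g_B=\sum_{\varnothing\ne S\subseteq B}F_S.
\end{equation}

Fix $\eta\in(0,1]$, to be chosen later, and set
$$p:=\tfrac12\P(Z>2/\eta),\qquad m:=\lceil C_0/(\eta p)\rceil,\qquad J:=\lceil1/(\eta^2p)\rceil.$$
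Suppose that a square $B$ of side $\ell$ is divided into $m^2$ subsquares $D$ of side $\ell/m$. Let $X$ be a bounded function of $\omega_B$ and of an independent random element $Y$. We define the \emph{additivity defect}
$$\delta_B(X):=\sum_D\|\Delta_DX\|_2^2-\|\Delta_BX\|_2^2.$$
For a set $\II$ of subsquares, let $X_\II:=\prod_{D\in\II}\Delta_D\prod_{D\notin\II}\E_DX$. These terms are orthogonal, also conditionally on $Y$. Therefore,
\begin{equation}
\label{def_eq}
\delta_B(X)=\sum_{\II\ne\varnothing}(|\II|-1)\|X_\II\|_2^2.
\end{equation}
In particular, $\delta_B$ is a non-negative quadratic form, so that $\delta_B(X-X')\le2\delta_B(X)+2\delta_B(X')$.

The key step is that a function which is nearly additive and obeys perimeter bounds at both scales must have small fluctuations.

\begin{lemma}[One-scale bound]
\label{one_lem}
Assume that $|\Delta_BX|\le\kappa\ell$, and that $|\Delta_DX|\le\kappa\ell/m$ for each subsquare $D$. Then
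$$\|\Delta_BX\|_2^2\le\kappa^2\eta^2\ell^2+\frac2p\,\delta_B(X).$$
\end{lemma}

We postpone its proof to the end of this section.

\begin{proof}[Proof of Theorem \ref{stab_thm}]
\emph{Choice of parameters.} The Gaussian tail gives $p\ge\exp(-C/\eta^2)$. Hence, $\log\log(m^J)\le C_1/\eta^2$ for a universal $C_1$. We choose $\eta^2:=2C_1/\log\log N$. If $N_0$ is large enough, then $\eta\le1$ and $m^J\le\exp(\sqrt{\log N})\le N^{1/4}$.

Let $Q^\circ\subseteq Q_n$ be a largest square whose side is a multiple of $m^J$. It misses a fraction at most $2m^J/n\le2N^{-3/4}$ of $Q_n$. For $0\le k\le J$, let $\BB_k$ be the partition of $Q^\circ$ into squares of side $m^k$. Define $\BB_k'$ in the same way for $Q_{n'}$.

\emph{Choice of the scale.} Put
$$I_k:=\frac1{|Q^\circ|}\sum_{B\in\BB_k}\|\Delta_BF\|_2^2.$$
Then $I_0\le K^2$ by {\bf (S1)}, and
$$I_{k-1}-I_k=\frac1{m^{2k}|\BB_k|}\sum_{B\in\BB_k}\delta_B(F)\ge0.$$
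These differences sum to at most $K^2$, and the same holds for $F'$. Thus, there is some $k\in\{1,\dots,J\}$ such that, with $\ell:=m^k$, $\BB:=\BB_k$ and $\BB':=\BB_k'$,
\begin{equation}
\label{pig_eq}
\frac1{|\BB|}\sum_{B\in\BB}\delta_B(F)+\frac1{|\BB'|}\sum_{B'\in\BB'}\delta_{B'}(F')\le\frac{2K^2\ell^2}J.
\end{equation}

\emph{Comparison of two squares.} Fix $B\in\BB$ and $B'\in\BB'$, and couple $\omega$ and $\omega'$ as in the theorem. Let $X:=F(\omega)-F'(\omega')$, and let $Y$ consist of the variables of $\omega$ outside $B$ and those of $\omega'$ outside $B'$. Then $\Delta_BX=\Delta_BF(\omega)-\Delta_{B'}F'(\omega')$.

Let $D\subseteq B$ be any square, say of side $j$. Apply {\bf (S2)} to $F$ with $D$, and to $F'$ with the corresponding square in $B'$. The two terms $f_j(\omega_D)$ cancel. Hence, $X$ is within $2Kj$ of a function that does not depend on $\omega_D$, and $|\Delta_DX|\le4Kj$. Lemma \ref{one_lem} with $\kappa=4K$ now gives
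$$\|\Delta_BX\|_2^2\le16K^2\eta^2\ell^2+\frac4p\big(\delta_B(F)+\delta_{B'}(F')\big).$$
We average over $(B,B')$ and insert \eqref{pig_eq}. Since $pJ\ge\eta^{-2}$, the left-hand side of \eqref{stab_eq} is at most $24K^2\eta^2\ell^2=48C_1\e^2\ell^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stab_cor}]
Put $U_B:=\Delta_BF-g_B$, and define $g'_{B'}$ and $U'_{B'}$ analogously for $F'$. Conditionally on $\omega_B=\omega'_{B'}$, the variables $U_B$ and $U'_{B'}$ are independent and centered. Therefore, the summand in \eqref{stab_eq} equals
$$\|g_B-g'_{B'}\|_2^2+\|U_B\|_2^2+\|U'_{B'}\|_2^2,$$
and each of these three terms has average at most $C\e^2\ell^2$.

(a) By \eqref{hoef_eq}, the difference $F-\E[F]-\sum_Bg_B$ is the sum of the $F_S$ over all non-empty sets $S$ that lie in no square of $\BB$. Such a set either meets $Q_n\setminus Q^\circ$, or meets some $B\in\BB$ without being contained in it. The squared norm is thus at most
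$$\sum_{z\in Q_n\setminus Q^\circ}\|\Delta_{\{z\}}F\|_2^2+\sum_{B\in\BB}\|U_B\|_2^2\le2K^2N^{-3/4}n^2+C\e^2n^2.$$

(b) Let $s^2$ be the average of $\|g_B\|_2^2/\ell^2$ over $B\in\BB$, and define $s'$ likewise. We have $s^2\le I_0\le K^2$. The triangle inequality in $L^2$, applied with a uniformly chosen pair $(B,B')$, gives $|s-s'|\le C\e$. The $g_B$ are independent, so that $\|\sum_Bg_B\|_2^2=s^2|Q^\circ|$. Together with (a), this yields $|\sqrt{\Var(F)}/n-s|\le C\e$. The same holds for $F'$, which proves (b).

(c) For $z\in B$, let $z'$ be the corresponding point of $B'$. The functions $g_z-g'_{z'}$ are the first-order Hoeffding terms of $g_B-g'_{B'}$. Hence, by Jensen's inequality and orthogonality,
$$\Big\|\frac1{\ell^2}\sum_{z\in B}(g_z-g'_{z'})\Big\|_2^2\le\frac1{\ell^2}\sum_{z\in B}\|g_z-g'_{z'}\|_2^2\le\frac1{\ell^2}\|g_B-g'_{B'}\|_2^2.$$
Averaging over $(B,B')$ proves (c) with the windows replaced by their covered parts. Since $|g_z|,|g'_{z'}|\le K$, the uncovered parts add an error of at most $8KN^{-3/4}$.
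\end{proof}

\begin{proof}[Proof of Lemma \ref{one_lem}]
By scaling, we may assume that $\kappa\ell=1$. Write $\Delta_BX=W+W'$, where $W:=\sum_DX_{\{D\}}$ and $W':=\sum_{|\II|\ge2}X_\II$. By \eqref{def_eq}, we have $\|W'\|_2^2\le\delta_B(X)$.

The term $X_{\{D\}}=\E_{B\setminus D}\Delta_DX$ depends only on $(\omega_D,Y)$ and is bounded by $1/m$. Conditionally on $Y$, these terms are independent and centered. Their total conditional variance $s^2:=\E[W^2\,|\,Y]$ is at most $\E[(\Delta_BX)^2\,|\,Y]\le1$. On the event $\{s\ge\eta\}$, the first bound in \eqref{be_eq} gives
$$\P(W>2\,|\,Y)\ge\P(Z>2/\eta)-\frac{C_0}{m\eta}\ge p.$$
If $W>2$, then $|W'|\ge1$, because $|\Delta_BX|\le1$. Hence, $p\,\P(s\ge\eta)\le\|W'\|_2^2$. We conclude that
$$\|\Delta_BX\|_2^2=\E[s^2]+\|W'\|_2^2\le\eta^2+\P(s\ge\eta)+\|W'\|_2^2\le\eta^2+\frac2p\,\delta_B(X).\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{dos_thm}}

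Fix a Borel version of $\rho$ with values in $[0,\|\rho\|_\infty]$, and an energy range $[-E_0,E_0]$. In this section, constants and $O$-terms may depend on $H_0$, $\rho$ and $E_0$. They do not depend on $n$, on the boundary terms or on $E\in[-E_0,E_0]$.

For a site $x$ in the window, we split off its row and column:
$$H_n=\begin{pmatrix}d_x+V_x&k_x^*\\k_x&M_x\end{pmatrix}.$$
Here $d_x$ and $k_x$ are deterministic, and $M_x$ does not depend on $V_x$. If $E$ is not an eigenvalue of $M_x$, we define the \emph{threshold}
$$t_x(E):=E-d_x+k_x^*(M_x-E)^{-1}k_x.$$
For each fixed $E$, the threshold is defined almost surely, because $\det(M_x-E)$ is a non-zero polynomial in the potentials.

The first lemma says that the law of the threshold governs both the effect of resampling $V_x$ and the density of states. Its second part is a form of the usual spectral averaging identity \cite{aw}.

\begin{lemma}[Thresholds]
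\label{thr_lem}
\leavevmode
\begin{itemize}
\item[\rm (i)] For every $E$, almost surely, $N_n(E)=\Tr\one_{(-\infty,E]}(M_x)+\one\{V_x\le t_x(E)\}$.
\item[\rm (ii)] A version of the finite-volume density of states is
$$\nu_n(E)=\frac1{hn^2}\sum_x\E\big[\rho(t_x(E))\big].$$
\end{itemize}
\end{lemma}

Call a site of the window \emph{interior} if its distance to the sites outside the window exceeds $2R$. The second lemma allows us to deal with discontinuous $\rho$. It is the only place where {\bf (H3)} is used. We write $|A|$ for the Lebesgue measure of $A\subseteq\R$.

\begin{lemma}[Uniform absolute continuity]
\label{ac_lem}
There is a non-decreasing function $\theta$ with $\theta(r)\to0$ as $r\to0$ such that
$$\P(t_x(E)\in A)\le\theta(|A|)$$
for all $n$, all boundary terms, all interior sites $x$, all $|E|\le E_0$ and all Borel sets $A$ of finite measure.
\end{lemma}

We first deduce the theorem and then prove the two lemmas.

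\begin{proof}[Proof of Theorem \ref{dos_thm}]
Define the sub-probability measure
$$\pi_{n,E}(A):=\frac1{hn^2}\sum_{x\text{ interior}}\P(t_x(E)\in A).$$
The non-interior sites make up a fraction $O(1/n)$ of the window. So Lemma \ref{thr_lem}(ii) gives
\begin{equation}
\label{nu_eq}
\nu_n(E)=\int\rho\,\mathrm d\pi_{n,E}+O(1/n).
\end{equation}

\emph{Step 1: convergence in $L^2(\mu)$.} Put
$$G_{n,E}(v):=\frac1{hn^2}\sum_x\Big(\P(t_x(E)\ge v)-\P(t_x(E)\ge V_x)\Big).$$
Since $t_x(E)$ and $M_x$ are independent of $V_x$, Lemma \ref{thr_lem}(i) shows that the summand is a version of $\E[N_n(E)\,|\,V_x=v]-\E[N_n(E)]$. Thus, $G_{n,E}$ is obtained from $\gamma_{N_n(E)}$ by conditioning on one of its $h$ arguments and averaging over the choice of that argument. This operation is an $L^2$-contraction. By \eqref{reg_eq} and Corollary \ref{stab_cor}(c), for $n,n'\ge N\ge N_0$ and any two boundary terms,
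\begin{equation}
\label{l2_eq}
\|G_{n,E}-G_{n',E}\|_{L^2(\mu)}\le C(\log\log N)^{-1/2}.
\end{equation}

\emph{Step 2: convergence on intervals.} For $v<w$,
\begin{equation}
\label{inc_eq}
G_{n,E}(v)-G_{n,E}(w)=\pi_{n,E}([v,w))+O(1/n).
\end{equation}
Let $v\in\supp\mu$ and $r>0$. By \eqref{inc_eq} and Lemma \ref{ac_lem}, on the interval $(v-r,v+r)$ the function $G_{n,E}-G_{n',E}$ differs from its value at $v$ by at most $2\theta(r)+C/N$. This interval has positive $\mu$-measure, so that \eqref{l2_eq} yields
$$|G_{n,E}(v)-G_{n',E}(v)|\le2\theta(r)+\frac CN+\frac{C(\log\log N)^{-1/2}}{\sqrt{\mu((v-r,v+r))}}.$$
We let first $N\to\infty$ and then $r\to0$, and use \eqref{inc_eq} again. It follows that for any $v<w$ in $\supp\mu$, the sequence $\pi_{n,E}([v,w))$ is Cauchy, uniformly in $|E|\le E_0$ and in the boundary terms.

Moreover, for a fixed $n$ and a fixed boundary term, $E\mapsto\pi_{n,E}([v,w))$ is continuous. Indeed, at any given energy $E$, the function $t_x$ is almost surely continuous. For interior $x$, the law of $t_x(E)$ has no atoms by Lemma \ref{ac_lem}. Hence, dominated convergence applies.

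\emph{Step 3: approximation of $\rho$.} Let $r>0$. Choose a step function
$$\psi=\sum_{j\le q}c_j\one_{[v_j,w_j)}$$
with disjoint bounded intervals, with $0\le c_j\le\|\rho\|_\infty$, and with $\int|\rho-\psi|\le r^2$. We may assume that all endpoints lie in $\supp\mu$. To see this, move $v_j$ and $w_j$ to the smallest and the largest point of $[v_j,w_j]\cap\supp\mu$, and discard the interval if this set is empty. This replaces $\psi$ by zero only on a set where $\rho=0$ almost everywhere, so that the $L^1$-error does not increase.

By Markov's inequality, the set $\{|\rho-\psi|>r\}$ has Lebesgue measure at most $r$. Therefore, Lemma \ref{ac_lem} gives
$$\int|\rho-\psi|\,\mathrm d\pi_{n,E}\le r+\|\rho\|_\infty\theta(r)$$
for all $n$ and all $|E|\le E_0$. The right-hand side tends to zero with $r$. By Step 2, the functions $E\mapsto\int\psi\,\mathrm d\pi_{n,E}$ are continuous and form a uniformly Cauchy sequence. The same is then true for the functions $E\mapsto\int\rho\,\mathrm d\pi_{n,E}$.

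Now \eqref{nu_eq} shows that $\nu_n$ converges to a continuous function $\nu$, uniformly on $[-E_0,E_0]$ and uniformly over the boundary terms. Since $E_0$ was arbitrary, for all $E<E'$ we obtain
$$\NN(E')-\NN(E)=\lim_{n\to\infty}\int_E^{E'}\nu_n=\int_E^{E'}\nu.$$
Hence, $\NN$ is continuously differentiable with derivative $\nu$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{thr_lem}]
The Schur complement of $M_x-E$ in $H_n-E$ is the scalar $V_x-t_x(E)$. Thus, $H_n-E$ is congruent to $(V_x-t_x(E))\oplus(M_x-E)$, and (i) follows from Sylvester's law of inertia.

For (ii), fix all potentials other than $V_x$. The function $t_x$ is rational, and $t_x'\ge1$ between its poles. If $V_x=v$, then $(H_n-\zeta)^{-1}(x,x)=1/(v-t_x(\zeta))$ for non-real $\zeta$. Hence, the spectral measure of $H_n$ at $x$ has an atom of mass $1/t_x'(E)$ at each solution of $t_x(E)=v$, and no other mass. For a Borel function $\chi\ge0$, we change variables on each interval between the poles and get
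$$\int\rho(v)\,\chi(H_n)(x,x)\,\mathrm dv=\int\rho(v)\sum_{E\colon t_x(E)=v}\frac{\chi(E)}{t_x'(E)}\,\mathrm dv=\int\chi(E)\,\rho(t_x(E))\,\mathrm dE.$$
It remains to integrate over the other potentials and to sum over $x$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ac_lem}]
By {\bf (H2)} and {\bf (H3)}, there is a constant $c>0$ such that every site $x$ has a site $y\ne x$ with $|H_0(y,x)|\ge c$. Fix such a $y$ for our interior site $x$. By {\bf (H1)}, $y$ lies in the window and outside $\partial Q_n$, so that the boundary term vanishes in row $y$.

Put $u:=(M_x-E)^{-1}k_x$. Row $y$ of the equation $(M_x-E)u=k_x$ reads
$$\sum_{w\ne x}H_0(y,w)u(w)+(V_y-E)u(y)=H_0(y,x).$$
It involves only sites within distance $R$ of $y$, and there are at most $q_0:=h(2R+1)^2$ of them. Let $L>0$. On the event $\{|V_y|\le L\}$, one of these sites $w\ne x$ must satisfy
$$|u(w)|^2\ge\beta_L:=c^2\big(q_0\|H_0\|+L+E_0\big)^{-2}.$$

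Next, differentiating the resolvent gives $\partial t_x(E)/\partial V_w=-|u(w)|^2$. Moreover,
$$t_x(E)=V_x-\frac{\det(H_n-E)}{\det(M_x-E)},$$
and both determinants are affine in $V_w$. So, with all other potentials fixed, $V_w\mapsto t_x(E)$ is a M\"obius map, and is either constant or injective. A change of variables therefore shows that
$$\P\big(t_x(E)\in A,\ |u(w)|^2\ge\beta_L\big)\le\|\rho\|_\infty|A|/\beta_L.$$
By a union bound over $w$, the claim holds with
$$\theta(r):=\inf_{L>0}\Big(\mu\big(\R\setminus[-L,L]\big)+q_0\|\rho\|_\infty r/\beta_L\Big).\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{clt_thm}}

\begin{proof}[Proof of Theorem \ref{clt_thm}]
\emph{Variance and normal approximation.} By \eqref{reg_eq} and Corollary \ref{stab_cor}(b), the sequence $\sqrt{\Var(T_n(\varphi))}/n$ is Cauchy, uniformly over the boundary terms. Its limit $\sigma=\sigma(\varphi)$ satisfies
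$$\big|\sqrt{\Var(T_n(\varphi))}/n-\sigma\big|\le C\e_n,\qquad\text{where }\e_n:=K(\log\log n)^{-1/2}.$$

Now apply Corollary \ref{stab_cor}(a) with $F=F'=T_n(\varphi)$ and $N=n$. It shows that $(F-\E[F])/n$ is within $C\e_n$ of $W:=n^{-1}\sum_{B\in\BB}g_B$ in $L^2$. In particular, $s:=\sqrt{\Var(W)}$ satisfies $|s-\sigma|\le C\e_n$. The summands of $W$ are independent and centered. By {\bf (S1)}, they are bounded by $K\ell^2/n\le Kn^{-1/2}$. The second bound in \eqref{be_eq}, which is trivial if $s=0$, then gives
$$d_{\mathsf W}\Big(\frac{F-\E[F]}n,\sigma Z\Big)\le C\e_n+C_0Kn^{-1/2}+|s-\sigma|\le C\e_n.$$

\emph{Positivity.} Let $F=N_n(E)$, and let $\lambda\in(E-b,E-a)$ belong to the spectrum of $H_0$. Choose $r>0$ so small that $a':=E-\lambda-r>a$ and $b':=E-\lambda+r<b$. Then $\P(V_x\le a')>0$ and $\P(V_x\ge b')>0$.

By Weyl's criterion, there is a finitely supported unit vector $\xi$ with $\|(H_0-\lambda)\xi\|<r$. By {\bf (H2)}, every translate of $\xi$ has the same property after multiplication by a suitable phase function. For large $\ell$, we can place at least $c\ell^2$ such translates in a square $B$ of side $\ell$ in such a way that the $R$-neighborhoods of their supports are disjoint and lie above $B$. On their span, $\|(H_0-\lambda)\xi'\|<r\|\xi'\|$ for every $\xi'\ne0$. Hence, the restriction of $H_0$ to the sites above $B$ has at least $c\ell^2$ eigenvalues in $(\lambda-r,\lambda+r)=(E-b',E-a')$.

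Let $A_-$ be the event that all potentials above $B$ are at most $a'$, and $A_+$ the event that all of them are at least $b'$. Eigenvalues are monotone in the potential. Thus, every value of $f_\ell(\omega_B)$ on $A_-$ exceeds every value on $A_+$ by at least $c\ell^2$. By {\bf (S2)}, the function $g_B$ differs from $f_\ell(\omega_B)$ by a constant plus an error of at most $K\ell$. Fix $\ell$ so large that $c\ell^2-2K\ell\ge1$. The values of $g_B$ on $A_-$ and on $A_+$ are then at least $1$ apart, so that
$$\Var(g_B)\ge\P(A_-)\P(A_+)>0.$$
This lower bound depends neither on $n$ nor on the position of $B\subseteq Q_n$. Finally, $Q_n$ contains $\lfloor n/\ell\rfloor^2$ disjoint squares of side $\ell$, and \eqref{hoef_eq} shows that $\Var(F)$ is at least the sum of $\Var(g_B)$ over these squares. Hence, $\sigma^2\ge\P(A_-)\P(A_+)/\ell^2>0$.
\end{proof}

\end{document}
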